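\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\vol}{vol}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{prob}[thm]{Problem}
\numberwithin{equation}{section}

\begin{document}

\title[Statistical soliton resolution]{Microcanonical states of the Toda lattice resolve into solitons and radiation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
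Chatterjee proved a statistical form of the soliton resolution conjecture: a random state of the discrete nonlinear Schr\"odinger equation with prescribed mass and energy consists of radiation and at most one soliton. We prove such a theorem with arbitrarily many solitons of different amplitudes.

Prescribe the length and momentum of a long periodic Toda lattice together with its next $n+1$ conserved quantities. We show that a typical state is a finite sum of widely separated solitons and a uniformly small remainder. The power spectrum of the remainder is the reciprocal of a polynomial of degree at most $n$, and the spectral parameters of the solitons are zeros of the same polynomial.

Every family of $n$ distinct solitons occurs in this way. Moreover, if the prescribed values come from a fixed initial state, then as $n\to\infty$ the ensemble recovers the solitons that emerge from that state under the dynamics.
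\end{abstract}

\maketitle

\section{Introduction}

The Toda lattice
\begin{equation}\label{eq:toda}
\dot r_j=p_{j+1}-p_j,\qquad \dot p_j=e^{-r_{j-1}}-e^{-r_j}
\end{equation}
describes a chain of unit masses joined by exponential springs. Here $r_j$ is the stretch of the $j$th spring and $p_j$ is the momentum of the $j$th mass; we write $x_j=(r_j,p_j)$. Toda~\cite{Toda} found that it carries the solitons $x_j(t)=W_\lambda(j-v_\lambda t-\xi)$, where $\lambda=\pm2\cosh\kappa$ with $\kappa>0$, the velocity is $v_\lambda=\pm\kappa^{-1}\sinh\kappa$, and
\begin{equation}\label{eq:soliton}
W_\lambda(s)=\Big({-\log}\big[1+\sinh^2\!\kappa\,\sech^2(\kappa s)\big],\ \pm\sinh\kappa\,\big[\tanh\kappa s-\tanh\kappa(s-1)\big]\Big).
\end{equation}
Rapidly decaying data break up into finitely many of these waves and dispersive radiation; see~\cite{KT}. The soliton resolution conjecture predicts the same outcome for generic solutions of a wide class of dispersive equations.

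There is a long-standing proposal that the reason for this is statistical. Radiation carries almost all of the entropy, and solitons form when doing so leaves more phase space for the radiation. This picture was developed by Zakharov, Pushkarev, Shvets, and Yan'kov~\cite{ZPSY}, and later in~\cite{JTZ,RN}. The rigorous study of invariant measures for focusing equations began with Lebowitz, Rose, and Speer~\cite{LRS}.

Following work with Kirkpatrick~\cite{CK}, Chatterjee~\cite{Ch} turned the picture into a theorem. He considered the discrete focusing nonlinear Schr\"odinger equation on a large torus, with the total mass and energy held fixed. He proved that a uniformly chosen state is close in $\ell^\infty$ to a single soliton (or to zero), and that in the continuum limit this soliton is the ground state.

That theorem produces only one soliton, whereas the dynamics typically produces several of different sizes. Later results in this direction have a similar feature. In Nam's microcanonical ensembles with several constraints~\cite{Nam}, localization takes place at one site. The focusing Gibbs measures of~\cite{TW} concentrate, when they do, on one soliton. Several kinks appear in the sine-Gordon measures of~\cite{SSS}, but they are identical and their number is imposed by the boundary conditions. So can an invariant ensemble account for several different solitons? If it can, are they the ones that the dynamics selects?

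We answer both questions affirmatively for the Toda lattice. Its generalized Gibbs ensembles have been studied at positive energy density~\cite{Spohn,GM}, where no individual wave stands out from the background. We work instead at finite total energy, which is the regime of~\cite{Ch} and of the soliton resolution conjecture.

To define the ensembles, recall Flaschka's Jacobi matrix~\cite{Fl}
\[
(Jf)_j=e^{-r_j/2}f_{j+1}+e^{-r_{j-1}/2}f_{j-1}+p_jf_j ,
\]
and let $J_0$ be its value at $x=0$. Define the Chebyshev polynomials $c_m$ and $u_k$ by
\[
c_m(2\cos\theta)=2\cos m\theta,\qquad u_k(2\cos\theta)=\frac{\sin(k+1)\theta}{\sin\theta}.
\]
The length $\sum r_j$ and the traces $C_m=\frac1m\tr[c_m(J)-c_m(J_0)]$ are conserved, and $C_1=\sum p_j$ is the momentum. We arrange the remaining traces as
\[
E_0=C_2+\sum_j r_j=\sum_j\big[\tfrac12p_j^2+e^{-r_j}-1+r_j\big],\qquad E_k=C_{k+2}-C_k\quad\text{for }k\geq1 .
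\]

\begin{dfn}[Microcanonical ensemble]
Let $X_N$ be the space of states on $\Z_N=\Z/N\Z$ with $\sum r_j=\sum p_j=0$. Fix any positive sequence $\eps_N\to0$ with $\log(1/\eps_N)=o(N)$. Given $n\geq0$ and $e=(e_0,\dots,e_n)$, let $\PP_N$ be normalized Lebesgue measure on
\[
\Sigma_N=\{x\in X_N: |E_k(x)-e_k|\leq\eps_N\text{ for }k=0,\dots,n\}.
\]
\end{dfn}

The vector field~\eqref{eq:toda} is divergence free on $X_N$, and so $\PP_N$ is invariant.

We will describe solitons and radiation by measures on a common spectral line. Given a state $x$, interlace its coordinates into one sequence $y_{2j}=p_j$, $y_{2j+1}=-r_j$, and let $(Ay)_l=y_{l+1}+y_{l-1}$. We identify $x$ with $y$ when convenient. The \emph{power spectrum} of $x$ is the measure $\sigma[x]$ on $[-2,2]$ given by
\[
\int f\,d\sigma[x]=Q_f(x):=\tfrac12\langle y,f(A)y\rangle .
\]
Equipartition among the Fourier modes corresponds to the arcsine law $d\omega=\pi^{-1}(4-t^2)^{-1/2}\,dt$. To the soliton $W_\lambda$ we assign the measure
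\[
d\mu_\lambda=\sqrt{t^2-4}\,dt\quad\text{on the interval between }2\sgn\lambda\text{ and }\lambda .
\]
A \emph{configuration} is an at most countable multiset $\Lambda\subset\R\smallsetminus[-2,2]$, possibly empty, for which $\mu_\Lambda=\sum_{\lambda\in\Lambda}\mu_\lambda$ is a finite measure.

Write $M(\mu)=(\int u_k\,d\mu)_{k=0}^n$ for the moments of a measure. For $w=\sum_{k=0}^n w_ku_k$ and $m\in\R^{n+1}$, let $\langle w,m\rangle=\sum w_km_k$. Define the open cone
\[
\K=\{m:\langle w,m\rangle>0\text{ whenever }w\neq0,\ \deg w\leq n,\ w\geq0\text{ on }[-2,2]\}.
\]
For each $m\in\K$ there is a unique polynomial $w_m$ of degree at most $n$ that is positive on $[-2,2]$ and satisfies $M(\omega/w_m)=m$; see Lemma~\ref{lem:burg}. The entropy of radiation with moments $m$ is
\[
s(m)=-\int\log w_m\,d\omega\quad\text{for }m\in\K,\qquad s(m)=-\infty\quad\text{otherwise}.
\]

\begin{prob}\label{prob}
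Given $e\in\R^{n+1}$, maximize $s\big(e-M(\mu_\Lambda)\big)$ over all configurations $\Lambda$.
\end{prob}

Let $S(e)$ be the supremum and let $\F^n=\{e:S(e)>-\infty\}$. This set is open, and by Proposition~\ref{prop:trace} its closure contains the value of $(E_0,\dots,E_n)$ at every finite energy state on $\Z$. For a maximizer $\Lambda$ we write $w_\Lambda=w_m$, where $m=e-M(\mu_\Lambda)$. Lastly, let $d$ be the bounded Lipschitz distance between finite measures on $[-2,2]$.

Our main result is that Problem~\ref{prob} governs the ensemble:

\begin{thm}[Statistical soliton resolution]\label{thm:main}
Fix $n\geq0$ and $e\in\F^n$.
\begin{enumerate}[label=(\roman*)]
\item Problem~\ref{prob} has a maximizer, and for almost every $e$ it has only one. Every maximizer $\Lambda$ is finite and consists of zeros of $w_\Lambda$. In particular, it takes at most $n$ distinct values.
\item For each $\delta>0$, the following holds with $\PP_N$-probability tending to $1$. There are a maximizer $\Lambda=\{\lambda_1,\dots,\lambda_K\}$ and points $\xi_1,\dots,\xi_K\in\R/N\Z$ at mutual distances at least $1/\delta$ such that
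\[
x=\sum_{i=1}^KW_{\lambda_i}(\cdot-\xi_i)+g,\qquad \|g\|_{\ell^\infty}<\delta,\qquad d\big(\sigma[g],\,\omega/w_\Lambda\big)<\delta .
\]
\end{enumerate}
\end{thm}

Throughout, a function on $\R$ or $\Z$ is transferred to the ring by evaluating it at the representative in $(-N/2,N/2]$.

Thus the radiation obeys a Rayleigh--Jeans law, and the solitons sit at poles of that law. By invariance and Fubini's theorem, a typical trajectory has this form for all but a vanishing fraction of any prescribed time interval $[0,T_N]$, however long.

For $n=0$ the theorem gives white noise and no solitons. For $n=1$ we have $\K=\{|m_1|<2m_0\}$, and so a soliton must be present when $|e_1|\geq2e_0$. In general, the bound of $n$ distinct solitons is attained, with no restriction on their amplitudes or directions:

\begin{thm}\label{thm:every}
Fix $n\geq1$ and distinct $\lambda_1,\dots,\lambda_n\in\R\smallsetminus[-2,2]$, and let $P(t)=\prod(t-\lambda_i)$. For all sufficiently small $\vartheta>0$, the constraints
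\[
e=M\big(\vartheta\,\omega/|P|+\mu_{\lambda_1}+\dots+\mu_{\lambda_n}\big)
\]
lie in $\F^n$, and $\{\lambda_1,\dots,\lambda_n\}$ is the unique maximizer of Problem~\ref{prob}.
\end{thm}

Finally, we compare statistics with dynamics. The solitons that emerge from a rapidly decaying state $\phi$ are the $W_\lambda$ with $\lambda\in\Lambda(\phi)$, where $\Lambda(\phi)$ is the set of eigenvalues of $J(\phi)$ outside $[-2,2]$; see~\cite{KT}.

\begin{thm}\label{thm:limit}
Let $\phi$ be an exponentially decaying state on $\Z$ that is neither zero nor a multisoliton. Then $(E_0(\phi),\dots,E_n(\phi))\in\F^n$ for every $n$. If $\Lambda_n$ is any corresponding maximizer, then for either sign and each $t>2$ with $\pm t\notin\Lambda(\phi)$,
\[
\#\{\lambda\in\Lambda_n:\pm\lambda>t\}=\#\{\lambda\in\Lambda(\phi):\pm\lambda>t\}\quad\text{for all large }n .
\]
\end{thm}

These results use integrability in an essential way. They do not address several solitons for non-integrable equations, where the additional conserved quantities are unavailable.

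As in~\cite{Ch}, we begin by splitting a state into localized profiles and radiation, and by computing the volume occupied by the radiation. The difficulty is to identify the profiles. With many constraints they solve a nonconvex problem of high order, and there may be infinitely many of them. We use the trace formulas of Case and Killip--Simon~\cite{Case,KS}, which exhibit all of the $E_k$ as moments of one positive measure. Any part of this measure that a profile places in $[-2,2]$ could be given to the radiation instead, and this would strictly increase the entropy. The profiles are therefore multisolitons. Volume estimates on the exponential scale cannot distinguish a multisoliton from a sum of distant solitons; for that step we use the invariance of $\PP_N$.

Two of our lemmas adapt arguments from Laurens' variational characterization of KdV multisolitons~\cite{La}. Lemma~\ref{lem:rigid} obtains decay from an Euler--Lagrange equation, and Lemma~\ref{lem:steinig} counts sign changes by a method that goes back to Steinig~\cite{St}.

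Section~\ref{sec:prelim} collects the scattering theory that we need. In Section~\ref{sec:cons} we extend the trace formulas to the energy space and characterize multisolitons there. Section~\ref{sec:max} studies Problem~\ref{prob}, and Section~\ref{sec:vol} contains the volume estimates. We prove Theorem~\ref{thm:main} in Section~\ref{sec:main}, and Theorems~\ref{thm:every} and~\ref{thm:limit} in Section~\ref{sec:last}.

\section{Preliminaries}\label{sec:prelim}

For an exponentially decaying state $x$ on $\Z$, let $T(z)$ and $R(z)$ be the transmission and reflection coefficients of $J$ at energy $z+z^{-1}$. The following facts are classical; see~\cite[Chs.~10, 13, 14]{Te} and~\cite{KT}.

\begin{prop}[Scattering theory]\label{prop:scat}
Suppose that $x$ decays exponentially.
\begin{enumerate}[label=(\roman*)]
\item The function $1/T$ is holomorphic in the unit disk, real on $(-1,1)$, and meromorphic near the closed disk. Its zeros in the disk are simple and finite in number. They are the points $z$ with $z+z^{-1}\in\Lambda(x)$.
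\item We have $|T|^2+|R|^2=1$ on the unit circle.
\item Near $z=0$ we have $\log(1/T(z))=\frac12\sum r_j-\sum_{m\geq1}C_mz^m$.
\item If $R\equiv0$, then $x$ is called a \emph{multisoliton}. The solution of~\eqref{eq:toda} with this initial state satisfies
\[
\Big\|x(t)-\sum_{\lambda\in\Lambda(x)}W_\lambda(\cdot-v_\lambda t-\xi_\lambda)\Big\|_{\ell^\infty}\to0\quad\text{as }t\to\infty
\]
for some $\xi_\lambda\in\R$. The state $W_\lambda(\cdot-\xi)$ has $R\equiv0$ and the single eigenvalue $\lambda$.
\end{enumerate}
\end{prop}

Note that $\lambda\mapsto v_\lambda$ is injective, so the solitons in~(iv) separate.

We will use the trace formulas in the following form.

\begin{lem}\label{lem:trace}
Suppose that $x$ decays exponentially. Let $\nu[x]$ be the image under $\theta\mapsto2\cos\theta$ of the nonnegative measure $\frac4\pi\sin^2\theta\,\log|T(e^{i\theta})|^{-1}\,d\theta$ on $(0,\pi)$. Then
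\begin{equation}\label{eq:trace}
E_k(x)=\int u_k\,d\mu[x]\quad\text{for all }k\geq0,\qquad\text{where}\quad\mu[x]=\nu[x]+\mu_{\Lambda(x)} .
\end{equation}
\end{lem}

\begin{proof}
Write the eigenvalues as $\lambda_i=2\varsigma_i\cosh\kappa_i$ with $\varsigma_i=\pm1$, so that the zeros of $1/T$ are $\varsigma_ie^{-\kappa_i}$. Let $\ell_m=\frac1\pi\int_0^\pi\cos(m\theta)\log|T|^{-1}\,d\theta$. By Proposition~\ref{prop:scat}(i), $1/T$ is a finite Blaschke product times an outer function. Comparing the Taylor coefficients of its logarithm with~(iii) gives
\[
\tfrac12\sum_j r_j=\ell_0-\sum_i\kappa_i,\qquad C_m=-2\ell_m+\sum_i\varsigma_i^m\,\frac{2\sinh m\kappa_i}{m}.
\]
Consequently, for every $k\geq0$,
\[
E_k=2(\ell_k-\ell_{k+2})+\sum_i\varsigma_i^k\int_0^{\kappa_i}2\big[\cosh(k+2)s-\cosh ks\big]\,ds .
\]
Now $2[\cos k\theta-\cos(k+2)\theta]=4\sin^2\theta\,u_k(2\cos\theta)$, and so the first term is $\int u_k\,d\nu[x]$. Likewise, the $i$th summand is $\int_0^{\kappa_i}4\sinh^2s\,u_k(2\varsigma_i\cosh s)\,ds=\int u_k\,d\mu_{\lambda_i}$.
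\end{proof}

For a configuration $\Lambda$, let $n_\Lambda(t)$ be the number of its points in $(t,\infty)$ if $t>2$, and in $(-\infty,t)$ if $t<-2$. Then
\begin{equation}\label{eq:count}
d\mu_\Lambda=n_\Lambda(t)\sqrt{t^2-4}\,dt .
\end{equation}
The function $n_\Lambda$ is integer valued and monotone on each half-line. A bound on the mass of $\mu_\Lambda$ confines $\Lambda$ to a compact set, and also bounds $n_\Lambda(t)$ for each $|t|>2$.

\section{The conserved quantities}\label{sec:cons}

Our first task is to identify the quadratic part of $E_k$. Let $\tau$ denote the shift $(\tau x)_j=x_{j+1}$.

\begin{lem}\label{lem:local}
For each $k$ there is a smooth function $G_k$ of finitely many coordinates, vanishing to third order at the origin, such that
\begin{equation}\label{eq:local}
E_k(x)=Q_{u_k}(x)+\sum_jG_k(\tau^jx).
\end{equation}
This holds for exponentially decaying states on $\Z$, and for all states on $\Z_N$ once $N$ is large.
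\end{lem}

\begin{proof}
The diagonal entries of $c_m(J)$ are translates of a single smooth function of finitely many coordinates. By Taylor's theorem,~\eqref{eq:local} therefore holds with $Q_{u_k}$ replaced by the sum of a linear form and a quadratic form. Both forms are translation invariant and of finite range. It suffices to identify them on finitely supported states on $\Z$.

Fix such a state $x$ and let $\eps\to0$. For each $\theta\in(0,\pi)$, the Born approximation for the state $\eps x$ reads
\[
|R(e^{i\theta})|=\frac{\eps}{2\sin\theta}\Big|\sum_j(p_j-e^{i\theta}r_j)e^{2ij\theta}\Big|+O(\eps^2)=\frac{\eps\,|\widehat y(\theta)|}{2\sin\theta}+O(\eps^2),
\]
where $\widehat y(\theta)=\sum y_le^{il\theta}$. So in the variable $\theta$, the density of $\eps^{-2}\nu[\eps x]$ converges pointwise to $\frac1{2\pi}|\widehat y|^2$, which is the density of $\sigma[x]$. By Fatou's lemma, every weak limit of $\eps^{-2}\mu[\eps x]$ dominates $\sigma[x]$. These measures have a common compact support. Their masses $\eps^{-2}E_0(\eps x)$ converge to $\frac12\|x\|^2_{\ell^2}$, which is the mass of $\sigma[x]$. Hence they converge to $\sigma[x]$, and~\eqref{eq:trace} yields $\eps^{-2}E_k(\eps x)\to Q_{u_k}(x)$.
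\end{proof}

Formula~\eqref{eq:local} extends $E_k$ to a $C^1$ functional on $\ell^2=\ell^2(\Z;\R^2)$. Since $E_0$ bounds the $\ell^2$ norm, the flow~\eqref{eq:toda} is global on this space. For $x\in\ell^2$ the operator $J-J_0$ is compact, and so the spectrum of $J$ outside $[-2,2]$ is a discrete set $\Lambda(x)$ of eigenvalues. They are simple, by constancy of the Wronskian.

\begin{prop}\label{prop:trace}
For every $x\in\ell^2$ there is a unique finite measure $\nu[x]\geq0$ on $[-2,2]$ for which~\eqref{eq:trace} holds.
\end{prop}

\begin{proof}
Let $x^L$ be the restriction of $x$ to $[-L,L]$. The measures $\mu[x^L]$ have a common compact support, and their moments converge to the $E_k(x)$. They therefore converge weakly to a measure with these moments. As $J(x^L)\to J(x)$ in norm, we have $n_{\Lambda(x^L)}(t)\to n_{\Lambda(x)}(t)$ for every $|t|>2$ outside $\Lambda(x)$. By~\eqref{eq:count}, the limit agrees with $\mu_{\Lambda(x)}$ off $[-2,2]$. Uniqueness holds because a compactly supported measure is determined by its moments.
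\end{proof}

Next we show that the vanishing of $\nu[x]$ detects multisolitons, even though no decay beyond $\ell^2$ is assumed.

\begin{lem}\label{lem:rigid}
If $x\in\ell^2$ has $\nu[x]=0$ and $\Lambda(x)$ finite, then $x$ is a multisoliton.
\end{lem}

\begin{proof}
Write $\Lambda(x)=\{\lambda_1,\dots,\lambda_K\}$. Choose $\lambda_i'$ slightly closer to the origin than $\lambda_i$, so that the closed intervals with endpoints $\lambda_i'$ and $\lambda_i$ are disjoint from each other and from $[-2,2]$. Let
\[
w(t)=\prod_{i=1}^K(t-\lambda_i)(t-\lambda_i')\qquad\text{and}\qquad E_w(x')=\int w\,d\mu[x'] .
\]
Then $E_w$ is a linear combination of $E_0,\dots,E_{2K}$, and $w>0$ near $[-2,2]$. Moreover, $\lambda\mapsto\int w\,d\mu_\lambda$ has a local minimum at each $\lambda_i$.

If $x'$ is close to $x$ in $\ell^2$, then $J(x')$ has exactly one eigenvalue near each $\lambda_i$, and its other eigenvalues are near $\pm2$. Those other eigenvalues and the measure $\nu[x']$ contribute nonnegatively to $E_w(x')$. Hence
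\[
E_w(x')\geq\sum_i\int w\,d\mu_{\lambda_i}=E_w(x).
\]
So $x$ is a critical point of $E_w$. By~\eqref{eq:local}, this means that
\[
w(A)y=F,\qquad\text{where}\quad|F_l|\leq C\sum_{|i-l|\leq C}y_i^2 .
\]
Since $1/w$ is analytic near $[-2,2]$, the matrix entries of $w(A)^{-1}$ decay exponentially. Thus for some $\gamma>0$,
\[
|y_l|\leq C\sum_ie^{-2\gamma|i-l|}y_i^2 .
\]
Let $h_l=\min\{e^{\gamma|l|},L\}$, so that $h_l\leq e^{\gamma|i-l|}h_i$. Using that $y_i\to0$, we obtain
\[
\sup_lh_l|y_l|\leq C'\sup_ih_iy_i^2\leq C''+\tfrac12\sup_ih_i|y_i|
\]
with constants independent of $L$. Sending $L\to\infty$ shows that $x$ decays exponentially. Now Lemma~\ref{lem:trace} applies, and $\nu[x]=0$ forces $|T|\equiv1$ and $R\equiv0$.
\end{proof}

\section{Entropy maximizers}\label{sec:max}

We begin with the standard properties of Burg's maximum entropy spectrum~\cite{Burg}.

\begin{lem}\label{lem:burg}
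For each $m\in\K$ there is a unique polynomial $w_m$ of degree at most $n$, positive on $[-2,2]$, with $M(\omega/w_m)=m$. For all $m\in\R^{n+1}$,
\begin{equation}\label{eq:dual}
s(m)=\inf\Big\{\langle w,m\rangle-1-\int\log w\,d\omega:\ \deg w\leq n,\ w>0\text{ on }[-2,2]\Big\}.
\end{equation}
If $m\in\K$, then the infimum is attained at $w_m$. The function $s$ is smooth on $\K$, and its differential at $m$ is $\langle w_m,\cdot\rangle$.
\end{lem}

\begin{proof}
If $m\notin\K$, there is a nonzero $v\geq0$ with $\langle v,m\rangle\leq0$. Taking $w=1+tv$ with $t\to\infty$ shows that the infimum is $-\infty$.

Let $m\in\K$. On the cone of polynomials that are nonnegative on $[-2,2]$ we have $\langle w,m\rangle\geq c\|w\|$. The functional in~\eqref{eq:dual} is therefore coercive on this cone. It is also lower semicontinuous and strictly convex, so it has a unique minimizer $w$. If $w$ vanished somewhere on $[-2,2]$, then $w(2\cos\theta)$ would vanish to at least second order and $\int d\omega/w$ would diverge. Adding a small constant to $w$ would then lower the functional. So $w>0$.

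The critical point equation is $M(\omega/w)=m$. It implies $\langle w,m\rangle=1$, which gives~\eqref{eq:dual}. The Hessian $(\int u_ku_lw^{-2}\,d\omega)_{k,l}$ is positive definite, and so the remaining claims follow from the implicit function theorem.
\end{proof}

Taking $w=1/m_0$ in~\eqref{eq:dual} gives $s(m)\leq\log m_0$ on $\K$. In particular, $S(e)\leq\log e_0$ on $\F^n$. As $s$ is continuous on the open set $\K$, the supremum $S(e)$ is unchanged if we only allow finite configurations.

\begin{lem}\label{lem:zeros}
If $e\in\F^n$ and $\Lambda$ is a maximizer, then $w_\Lambda$ vanishes on $\Lambda$ and $\Lambda$ is finite.
\end{lem}

\begin{proof}
Move one point $\lambda\in\Lambda$ and keep the others fixed. By Lemma~\ref{lem:burg}, the derivative of the entropy is $-\sgn(\lambda)\,w_\Lambda(\lambda)\sqrt{\lambda^2-4}$, and this must vanish. So $\Lambda$ takes at most $n$ values. Each has finite multiplicity because $\mu_\Lambda$ is a finite measure.
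\end{proof}

The existence of a maximizer will fall out of Section~\ref{sec:main}. The last result of this section says that $n+1$ moments determine a family of $n$ distinct solitons, even among competitors that contain radiation and infinitely many solitons.

\begin{lem}\label{lem:steinig}
Let $\Lambda_0$ consist of at most $n$ distinct points, each with multiplicity one. Suppose that $\nu\geq0$ is a finite measure on $[-2,2]$, that $\Lambda$ is a configuration, and that $M(\nu+\mu_\Lambda)=M(\mu_{\Lambda_0})$. Then $\Lambda=\Lambda_0$ and $\nu=0$.
\end{lem}

\begin{proof}
Let $D=n_\Lambda-n_{\Lambda_0}$, and let $K_\pm$ be the number of points of $\Lambda_0$ with $\pm\lambda>2$. On $(2,\infty)$ the function $D$ is integer valued and eventually zero. It can increase only at $K_+$ points, and by at most one at each.

Read the nonzero signs of $D$ from left to right, starting with an extra plus sign at $t=2$. A run of minus signs that is followed by a plus sign accounts for two sign changes, and it requires two increases of $D$. A final run of minus signs accounts for one sign change, and it requires one increase. So there are at most $K_+$ sign changes. In the same way, there are at most $K_-$ on $(-\infty,-2)$.

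Placing a simple zero at each sign change, we obtain a polynomial $v\neq0$ of degree at most $n$ with $v\geq0$ on $[-2,2]$ and $vD\geq0$ elsewhere. By hypothesis,
\[
0=\int v\,d\nu+\int_{|t|>2}v(t)D(t)\sqrt{t^2-4}\,dt .
\]
Thus $D=0$ almost everywhere and $\Lambda=\Lambda_0$. Comparing total masses then gives $\nu=0$.
\end{proof}

\section{Volume asymptotics}\label{sec:vol}

Fix $e\in\F^n$. We write $\vol$ for Lebesgue measure on $X_N$, and we normalize by $Z_N=(2\pi\mathrm{e}/N)^{N-1}$, where $\mathrm{e}$ is Euler's number.

In the coordinates $y$, the space $X_N$ is the orthogonal complement of the eigenvectors of $A$ with eigenvalues $\pm2$. Let $\Pi$ be the orthogonal projection onto it. On $X_N$, the eigenvalues of $A$ are $t_l=2\cos(\pi l/N)$ for $l=1,\dots,N-1$, each with multiplicity two. So for every continuous $f>0$ on $[-2,2]$,
\begin{equation}\label{eq:gauss}
\int_{X_N}\exp(-NQ_f)=\Big(\frac{2\pi}N\Big)^{N-1}\prod_{l=1}^{N-1}\frac1{f(t_l)}=Z_N\exp\Big({-N}\Big[1+\int\log f\,d\omega+o(1)\Big]\Big).
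\end{equation}

We first bound the volume of the whole shell from below.

\begin{prop}\label{prop:lower}
We have $\liminf_{N\to\infty}\frac1N\log\big(\vol(\Sigma_N)/Z_N\big)\geq S(e)$.
\end{prop}

\begin{proof}
Fix a finite configuration $\Lambda=\{\lambda_1,\dots,\lambda_K\}$ with $m=e-M(\mu_\Lambda)\in\K$, and let $w=w_m$. Write $E=(E_0,\dots,E_n)$. The states
\[
\psi_N=\Pi\sum_{i=1}^KW_{\lambda_i}(\cdot-\lfloor iN/K\rfloor)
\]
are bounded in $\ell^1$. The projection changes the sum by $O(N^{-1/2})$ in $\ell^2$, and so $E(\psi_N)\to M(\mu_\Lambda)$.

Let $g$ be the Gaussian vector in $X_N$ with density proportional to $\exp(-NQ_w)$. In order to meet the constraints accurately, we introduce $n+1$ parameters. Fix $\eta\in(0,1)$. For $\alpha\in\R^{n+1}$ with $|\alpha|\leq2\eta$, set
\[
h_\alpha=\sum_{k=0}^n\alpha_ku_k,\qquad D_\alpha=\exp\big(\tfrac12h_\alpha(A)\big),\qquad F(\alpha)=M\big(\exp(h_\alpha)\,\omega/w\big).
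\]
By the law of large numbers, $Q_f(g)\to\int f\,d\omega/w$ in probability for each continuous $f$. Every coordinate of $D_\alpha g$ is Gaussian with variance $O(1/N)$, so $\|D_\alpha g\|_{\ell^\infty}\to0$ in probability. In~\eqref{eq:local}, the terms that couple $\psi_N$ to $D_\alpha g$ and the cubic terms in $D_\alpha g$ are $O(\|D_\alpha g\|_{\ell^\infty})$ as long as $\|g\|_{\ell^2}$ is bounded. Therefore
\begin{equation}\label{eq:adjust}
E(\psi_N+D_\alpha g)-e\to F(\alpha)-F(0)\quad\text{in probability}.
\end{equation}
When $\|g\|_{\ell^2}$ is bounded, the left side is Lipschitz in $\alpha$ uniformly in $N$. So the convergence is uniform in $\alpha$.

The map $F$ is the gradient of a strictly convex function, and hence $\alpha\cdot(F(\alpha)-F(0))\geq c>0$ on the sphere $|\alpha|=\eta$. By~\eqref{eq:adjust} and Brouwer's theorem, for large $N$ there is an event $\Gamma_N\subset X_N$ of probability at least $\frac12$ on which
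\[
\|g\|_{\ell^2}\leq C,\qquad Q_w(g)\geq1-\eta,\qquad E(\psi_N+D_\alpha g)=e\ \text{ for some }|\alpha|\leq\eta .
\]
The second property bounds the Gaussian density on $\Gamma_N$ from above. Together with~\eqref{eq:gauss}, it gives
\[
\vol(\Gamma_N)\geq Z_N\exp\big(N[s(m)-\eta-o(1)]\big).
\]
For $g\in\Gamma_N$, the other two properties show that $\psi_N+D_\alpha g\in\Sigma_N$ for all $\alpha$ in a ball of radius $c\eps_N$. As $|\log\det D_\alpha|\leq C_n\eta N$, Fubini's theorem yields
\[
c\,\eps_N^{n+1}\vol(\Gamma_N)\leq\int_{|\alpha|\leq2\eta}\vol\{g:\psi_N+D_\alpha g\in\Sigma_N\}\,d\alpha\leq C\exp(C_n\eta N)\vol(\Sigma_N).
\]
Recall that $\log(1/\eps_N)=o(N)$. Let $N\to\infty$, then let $\eta\to0$, and finally take the supremum over $\Lambda$.
\end{proof}

For the upper bound we need a compact space that remembers every localized profile of a state. The following construction is a lattice analogue of the compactification of Mukherjee and Varadhan~\cite{MV}.

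Choose $B$ so that $E_0(x)\leq e_0+1$ implies $\|x\|_{\ell^2}\leq B$, both on $\Z$ and on $\Z_N$. We take $N$ large enough that $\eps_N\leq1$. Let $\X$ be the compact space of sequences on $\Z$ with $\sup|x_j|\leq B$, in the product topology. We regard states on $\Z_N$ as periodic elements of $\X$. For $x\in\Sigma_N$ and for $\phi\in\ell^2$ with $\|\phi\|_{\ell^2}\leq B$, define measures on $\X\smallsetminus\{0\}$ by
\[
\mm[x]=\sum_{j\in\Z_N}\delta_{\tau^jx},\qquad\mm[\phi]=\sum_{j\in\Z}\delta_{\tau^j\phi}.
\]
Each compact subset of $\X\smallsetminus\{0\}$ lies in a set $\{\max_{|j|\leq L}|x_j|\geq\eta\}$, and these measures give such a set mass at most $(2L+1)B^2/\eta^2$. Consequently, the pairs
\[
\zeta[x]=(\mm[x],\sigma[x]),\qquad x\in\Sigma_N,
\]
lie in a fixed compact metrizable space, with the vague topology in the first component and the weak topology in the second. We call $\zeta$ a \emph{limit state} if $\zeta[x_N]\to\zeta$ for some $x_N\in\Sigma_N$ along a sequence $N\to\infty$.

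The next lemma is the concentration compactness principle~\cite{Lions} in this setting.

\begin{lem}\label{lem:profiles}
Suppose that $x_N\in\Sigma_N$ and $\zeta[x_N]\to(\mm,\sigma)$. Along a subsequence, there are at most countably many nonzero profiles $\phi^i\in\ell^2$, and centers $j_N^i\in\Z_N$ whose mutual distances diverge, such that $\tau^{j^i_N}x_N\to\phi^i$ in $\X$ and
\begin{equation}\label{eq:rem}
\lim_{L\to\infty}\limsup_{N\to\infty}\Big\|x_N-\sum_{i\leq L}\phi^i(\cdot-j_N^i)\Big\|_{\ell^\infty}=0 .
\end{equation}
Moreover:
\begin{enumerate}[label=(\alph*)]
\item We have $\mm=\sum_i\mm[\phi^i]$. In particular, $\mm$ determines the profiles up to order and translation.
\item For every finite set $I$ of indices,
\[
\sigma\Big[x_N-\sum_{i\in I}\phi^i(\cdot-j^i_N)\Big]\to\sigma-\sum_{i\in I}\sigma[\phi^i].
\]
\item The measure $\rho=\sigma-\sum_i\sigma[\phi^i]$ is nonnegative, and $e=M\big(\rho+\sum_i\mu[\phi^i]\big)$.
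\item For each $t\in\R$, the solutions of~\eqref{eq:toda} satisfy $\mm[x_N(t)]\to\sum_i\mm[\phi^i(t)]$.
\end{enumerate}
\end{lem}

\begin{proof}
Suppose that $L$ profiles have been chosen. If the remainder in~\eqref{eq:rem} tends to zero in $\ell^\infty$, we stop. Otherwise, let $j^{L+1}_N$ be a point where the remainder is largest. Pass to a subsequence along which its maximum tends to the limit superior and its translate by $j_N^{L+1}$ converges pointwise. Call the limit $\phi^{L+1}$. The remainder tends to zero near the earlier centers, so the new center diverges from them. Fatou's lemma gives $\sum\|\phi^i\|_{\ell^2}^2\leq B^2$, and therefore $|\phi_0^{L+1}|\to0$. A diagonal argument yields~\eqref{eq:rem}.

By~\eqref{eq:rem}, any sequence of translates of $x_N$ with a nonzero limit in $\X$ stays a bounded distance from one of the centers, after passing to a subsequence. This proves~(a). For polynomial $f$ the form $Q_f$ has finite range, and the cross terms between the profiles and the remainder tend to zero. This proves~(b), and hence $\rho\geq0$.

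Next, cut off $G_k$ continuously near the set where all of its arguments are smaller than $\eta$. This produces a function in $C_c(\X\smallsetminus\{0\})$, and it changes the sums below by $O(\eta B^2)$. So~(a) gives
\[
\sum_{j}G_k(\tau^jx_N)\to\sum_i\sum_jG_k(\tau^j\phi^i)=\sum_i\big[E_k(\phi^i)-Q_{u_k}(\phi^i)\big].
\]
Together with~\eqref{eq:local} and Proposition~\ref{prop:trace}, this proves~(c).

Finally, the solutions $x_N(t)$ and $\phi^i(t)$ remain in $\X$ by conservation of energy. On $\X$, the vector field~\eqref{eq:toda} is Lipschitz for the norm $\sup_j2^{-|j|}|x_j|$, which induces the product topology. Gronwall's inequality then gives $\tau^{j^i_N}x_N(t)\to\phi^i(t)$. It also shows that translates of $x_N$ which tend to zero still do so at time $t$. So~(d) follows in the same way as~(a).
\end{proof}

The profiles occupy a negligible amount of phase space, and so only $\rho$ appears in the upper bound.

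\begin{prop}\label{prop:upper}
Let $\zeta$ be a limit state, with $\rho$ as in Lemma~\ref{lem:profiles}. For every continuous $f>0$ on $[-2,2]$ and every $\eta>0$, there is an open neighborhood $U$ of $\zeta$ such that
\[
\limsup_{N\to\infty}\frac1N\log\frac{\vol\{x\in\Sigma_N:\zeta[x]\in U\}}{Z_N}\leq\int f\,d\rho-1-\int\log f\,d\omega+\eta .
\]
\end{prop}

\begin{proof}
Let $b=\int f\,d\rho+\eta$, and choose a finite $L$ with $\sum_{i>L}Q_f(\phi^i)<\eta$. We claim that there is a neighborhood $U$ with the following property. For all large $N$, every $x\in\Sigma_N$ with $\zeta[x]\in U$ satisfies $Q_f(x-\psi)\leq b$ for some
\[
\psi=\sum_{i\leq L}\phi^i(\cdot-j_i),\qquad j_1,\dots,j_L\in\Z_N .
\]
Indeed, otherwise there would be a sequence of counterexamples with $\zeta[x_N]\to\zeta$. By Lemma~\ref{lem:profiles}(a), a subsequence has the same profiles $\phi^i$, and this contradicts part~(b).

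As $\Pi$ commutes with $A$, we have $Q_f(x-\Pi\psi)\leq Q_f(x-\psi)$. So the set in question is covered by $N^L$ translates of $\{g\in X_N:Q_f(g)\leq b\}$. This ellipsoid has volume at most $\exp(Nb)\int_{X_N}\exp(-NQ_f)$, and the result follows from~\eqref{eq:gauss}.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:main}

By compactness, every sequence $N\to\infty$ has a subsequence along which the law of $\zeta[x]$ under $\PP_N$ converges. Let $\PP$ be such a limit. Every point in its support is a limit state. We first compare the two volume estimates.

\begin{lem}\label{lem:support}
Let $\zeta$ be in the support of $\PP$. Then $\zeta$ has finitely many profiles, and each is a multisoliton. The union $\Lambda$ of the sets $\Lambda(\phi^i)$, counted with multiplicity, is a maximizer of Problem~\ref{prob}. Moreover, $\rho=\omega/w_\Lambda$.
\end{lem}

\begin{proof}
Along the subsequence, each open neighborhood of $\zeta$ has probability bounded away from zero. So Propositions~\ref{prop:lower} and~\ref{prop:upper} imply
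\begin{equation}\label{eq:key}
\int f\,d\rho-1-\int\log f\,d\omega\geq S(e)\quad\text{for all continuous }f>0 .
\end{equation}
Let $\nu=\sum_i\nu[\phi^i]$. By Lemma~\ref{lem:profiles}(c), $\Lambda$ is a configuration and
\[
m:=e-M(\mu_\Lambda)=M(\rho+\nu).
\]
For a polynomial $w$ of degree at most $n$ that is positive on $[-2,2]$, the inequality~\eqref{eq:key} becomes
\[
\langle w,m\rangle-1-\int\log w\,d\omega\geq S(e)+\int w\,d\nu .
\]
By~\eqref{eq:dual} we obtain $s(m)\geq S(e)$, and so $\Lambda$ is a maximizer.

Now take $w=w_\Lambda$. The left side then equals $S(e)$, which forces $\nu=0$. It also follows that $f=w_\Lambda$ gives equality in~\eqref{eq:key}. The first variation in $f$ must vanish there, which says that $\rho=\omega/w_\Lambda$.

By Lemma~\ref{lem:zeros}, $\Lambda$ is finite. Each profile has positive energy and $\nu[\phi^i]=0$, so it contributes at least one point to $\Lambda$. There are thus finitely many profiles, and they are multisolitons by Lemma~\ref{lem:rigid}.
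\end{proof}

Next we use the dynamics to rule out profiles with more than one soliton.

\begin{lem}\label{lem:single}
For $\PP$-almost every $\zeta$, each profile has the form $W_\lambda(\cdot-\xi)$.
\end{lem}

\begin{proof}
Let $\mathcal W\subset\X$ consist of $0$ and the states $W_\lambda(\cdot-\xi)$ that lie in $\X$. By~\eqref{eq:soliton}, this set is closed. Fix a nonnegative $f\in C_c(\X\smallsetminus\mathcal W)$. For a limit state $\zeta$, define
\[
f_t(\zeta)=\sum_i\int f\,d\mm[\phi^i(t)].
\]
By Lemma~\ref{lem:profiles}(d), this is bounded uniformly in $t$ and $\zeta$.

Fix $t$, and consider the joint law of $\zeta[x]$ and $\int f\,d\mm[x(t)]$ under $\PP_N$. By Lemma~\ref{lem:profiles}(d), any limit of these laws along our subsequence is supported on the graph of $f_t$. Its first marginal is $\PP$. Since $\PP_N$ is invariant, its second marginal is the law of $f_0$. Therefore
\[
\int f_t\,d\PP=\int f_0\,d\PP\quad\text{for all }t .
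\]

On the support of $\PP$ there are finitely many profiles, and they are multisolitons. By Proposition~\ref{prop:scat}(iv), all translates of $\phi^i(t)$ approach $\mathcal W$ uniformly as $t\to\infty$. So $f_t\to0$ pointwise on the support, and dominated convergence gives $\int f_0\,d\PP=0$. Applying this to countably many $f$, we conclude that $\mm$ is almost surely supported on $\mathcal W$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We start with~(ii). Suppose that it fails for some $\delta>0$. Then along a subsequence, the sets $Y_N\subset\Sigma_N$ of states without the stated decomposition satisfy $\PP_N(Y_N)\geq c>0$. Pass to a further subsequence so that the laws of $\zeta[x]$ under $\PP_N$ and under $\PP_N(\,\cdot\mid Y_N)$ converge to $\PP$ and $\PP'$. Then $\PP'\leq c^{-1}\PP$. So the support of $\PP'$ contains a state $\zeta$ that satisfies the conclusions of Lemmas~\ref{lem:support} and~\ref{lem:single}.

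Choose $x_N\in Y_N$ with $\zeta[x_N]\to\zeta$, and apply Lemma~\ref{lem:profiles}. The profiles are finitely many single solitons, their centers diverge from each other, and their parameters form a maximizer $\Lambda$. The remainder tends to zero in $\ell^\infty$ by~\eqref{eq:rem}. Its power spectrum tends to $\rho=\omega/w_\Lambda$ by part~(b). This contradicts $x_N\in Y_N$.

We turn to~(i). A maximizer exists by Lemma~\ref{lem:support}, and Lemma~\ref{lem:zeros} describes all maximizers. It remains to prove uniqueness for almost every $e$.

The function $S$ is lower semicontinuous, so it is locally bounded below on $\F^n$. As $e$ varies in a small ball, the optimal vectors $m=e-M(\mu_\Lambda)$ therefore lie in a set $\{s(m)\geq-C,\ m_0\leq C\}$. This set is closed by~\eqref{eq:dual}, and it is bounded because $|m_k|\leq(k+1)m_0$ on $\K$. So it is a compact subset of $\K$. For each optimal $m$ we have
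\[
S(e')\geq s(m+e'-e),\quad\text{with equality at }e'=e .
\]
It follows that $S$ is locally Lipschitz, and hence differentiable almost everywhere. At a point of differentiability, the same inequality shows that $dS(e)=\langle w_\Lambda,\cdot\rangle$ for every maximizer $\Lambda$.

At such a point, any two maximizers $\Lambda$ and $\Lambda'$ have the same polynomial $w$. Thus $M(\mu_\Lambda)=M(\mu_{\Lambda'})$, and both configurations consist of zeros of $w$. The function $n_\Lambda-n_{\Lambda'}$ is then constant on each of at most $n$ intervals and zero elsewhere. Integrating $\mu_\Lambda-\mu_{\Lambda'}$ against a polynomial of degree at most $n$ with matching signs shows that $\Lambda=\Lambda'$.
\end{proof}

\section{Proof of Theorems~\ref{thm:every} and~\ref{thm:limit}}\label{sec:last}

Both proofs use the following consequence of~\eqref{eq:count} and Helly's selection theorem. Consider a sequence of measures $\nu_l+\mu_{\Lambda_l}$ of bounded mass, with $\nu_l\geq0$ supported in $[-2,2]$. These measures have a common compact support. Along a subsequence, they converge weakly to a measure $\nu+\mu_\Lambda$ of the same form, and
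\begin{equation}\label{eq:helly}
n_{\Lambda_l}(t)\to n_\Lambda(t)\quad\text{for all }|t|>2\text{ with }t\notin\Lambda .
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:every}]
Let $\boldsymbol\lambda=(\lambda_1,\dots,\lambda_n)$. For $\vartheta'\in\R$ and $\boldsymbol\lambda'$ near $\boldsymbol\lambda$, define
\[
\Psi(\vartheta',\boldsymbol\lambda')=\vartheta'M\big(\omega/|P_{\boldsymbol\lambda'}|\big)+\sum_iM(\mu_{\lambda_i'}),\qquad P_{\boldsymbol\lambda'}(t)=\prod_i(t-\lambda_i').
\]
Our constraints are $e=\Psi(\vartheta,\boldsymbol\lambda)$. They lie in $\F^n$ because $\vartheta M(\omega/|P|)\in\K$.

Suppose that a polynomial $v$ of degree at most $n$ annihilates the range of $d\Psi(0,\boldsymbol\lambda)$. Then $v(\lambda_i)=0$ for all $i$, so $v=cP$. Also $\int v\,d\omega/|P|=0$, so $c=0$. By the inverse function theorem, $\Psi$ is injective near $(0,\boldsymbol\lambda)$.

Now let $\vartheta_l\downarrow0$, and let $\Lambda_l$ be any maximizer for $\Psi(\vartheta_l,\boldsymbol\lambda)$. Every weak limit of $\omega/w_{\Lambda_l}+\mu_{\Lambda_l}$ has moments $\Psi(0,\boldsymbol\lambda)$. By Lemma~\ref{lem:steinig}, it equals $\sum\mu_{\lambda_i}$. So by~\eqref{eq:helly}, for large $l$ the configuration $\Lambda_l$ has exactly one point $\lambda_{i,l}$ near each $\lambda_i$, and $\lambda_{i,l}\to\lambda_i$.

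These $n$ points are zeros of $w_{\Lambda_l}$, which has degree at most $n$. Hence $w_{\Lambda_l}$ has no other zeros, and $\Lambda_l$ has no other points. Writing $\boldsymbol\lambda_l=(\lambda_{1,l},\dots,\lambda_{n,l})$, we have $w_{\Lambda_l}=|P_{\boldsymbol\lambda_l}|/\vartheta_l'$ on $[-2,2]$ for some $\vartheta_l'>0$. Thus
\[
\Psi(\vartheta_l',\boldsymbol\lambda_l)=\Psi(\vartheta_l,\boldsymbol\lambda).
\]
The zeroth component of this identity shows that $\vartheta_l'\to0$. Injectivity then gives $\boldsymbol\lambda_l=\boldsymbol\lambda$ for all large $l$. As the sequences $\vartheta_l$ and $\Lambda_l$ were arbitrary, the theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:limit}]
Since $R\not\equiv0$, the measure $\nu[\phi]$ is nonzero and absolutely continuous. So $M(\nu[\phi])\in\K$ for every $n$, and~\eqref{eq:trace} shows that the constraints lie in $\F^n$.

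The measure $\omega/w_{\Lambda_n}+\mu_{\Lambda_n}$ has the same moments as $\mu[\phi]$ up to degree $n$. In particular, these measures have the same mass and hence a common compact support. Every weak limit has all of the moments of $\mu[\phi]$, and so it equals $\mu[\phi]$. By~\eqref{eq:helly}, we obtain $n_{\Lambda_n}(\pm t)\to n_{\Lambda(\phi)}(\pm t)$. Both sides are integers, so they agree for all large $n$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Burg} J.~P. Burg, \emph{Maximum entropy spectral analysis}, Ph.D. thesis, Stanford University, 1975.

\bibitem{Case} K.~M. Case, \emph{Orthogonal polynomials. II}, J. Math. Phys. \textbf{16} (1975).

\bibitem{Ch} S.~Chatterjee, \emph{Invariant measures and the soliton resolution conjecture}, Comm. Pure Appl. Math. \textbf{67} (2014).

\bibitem{CK} S.~Chatterjee and K.~Kirkpatrick, \emph{Probabilistic methods for discrete nonlinear Schr\"odinger equations}, Comm. Pure Appl. Math. \textbf{65} (2012).

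\bibitem{Fl} H.~Flaschka, \emph{The Toda lattice. II. Existence of integrals}, Phys. Rev. B \textbf{9} (1974).

\bibitem{GM} A.~Guionnet and R.~Memin, \emph{Large deviations for Gibbs ensembles of the classical Toda chain}, Electron. J. Probab. \textbf{27} (2022).

\bibitem{JTZ} R.~Jordan, B.~Turkington, and C.~L. Zirbel, \emph{A mean-field statistical theory for the nonlinear Schr\"odinger equation}, Phys. D \textbf{137} (2000).

\bibitem{KS} R.~Killip and B.~Simon, \emph{Sum rules for Jacobi matrices and their applications to spectral theory}, Ann. of Math. \textbf{158} (2003).

\bibitem{KT} H.~Kr\"uger and G.~Teschl, \emph{Long-time asymptotics of the Toda lattice for decaying initial data revisited}, Rev. Math. Phys. \textbf{21} (2009).

\bibitem{La} T.~Laurens, \emph{Multisolitons are the unique constrained minimizers of the KdV conserved quantities}, arXiv:2206.09050.

\bibitem{LRS} J.~L. Lebowitz, H.~A. Rose, and E.~R. Speer, \emph{Statistical mechanics of the nonlinear Schr\"odinger equation}, J. Stat. Phys. \textbf{50} (1988).

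\bibitem{Lions} P.-L. Lions, \emph{The concentration-compactness principle in the calculus of variations. The locally compact case, part 1}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire \textbf{1} (1984).

\bibitem{MV} C.~Mukherjee and S.~R.~S. Varadhan, \emph{Brownian occupation measures, compactness and large deviations}, Ann. Probab. \textbf{44} (2016).

\bibitem{Nam} K.~Nam, \emph{Large deviations and localization of the microcanonical ensembles given by multiple constraints}, Ann. Probab. \textbf{48} (2020).

\bibitem{RN} B.~Rumpf and A.~C. Newell, \emph{Coherent structures and entropy in constrained, modulationally unstable, nonintegrable systems}, Phys. Rev. Lett. \textbf{87} (2001).

\bibitem{SSS} K.~Seong, H.~Shen, and P.~Sosoe, \emph{Concentration and fluctuations of sine-Gordon measure around topological multi-soliton manifold}, preprint.

\bibitem{Spohn} H.~Spohn, \emph{Generalized Gibbs ensembles of the classical Toda chain}, J. Stat. Phys. \textbf{180} (2020).

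\bibitem{St} J.~Steinig, \emph{On some rules of Laguerre's, and systems of equal sums of like powers}, Rend. Mat. (6) \textbf{4} (1971).

\bibitem{Te} G.~Teschl, \emph{Jacobi operators and completely integrable nonlinear lattices}, Math. Surveys Monogr. \textbf{72}, Amer. Math. Soc., 2000.

\bibitem{Toda} M.~Toda, \emph{Wave propagation in anharmonic lattices}, J. Phys. Soc. Japan \textbf{23} (1967).

\bibitem{TW} L.~Tolomeo and H.~Weber, \emph{Phase transition for invariant measures of the focusing Schr\"odinger equation}, preprint, 2023.

\bibitem{ZPSY} V.~E. Zakharov, A.~N. Pushkarev, V.~F. Shvets, and V.~V. Yan'kov, \emph{Soliton turbulence}, JETP Lett. \textbf{48} (1988).

\end{thebibliography}

\end{document}
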